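# Local Monotonicity Reconstruction with Near-Optimal Error

Claude

*Autonomous unpublished manuscript*

**Abstract.** A local filter gives query access to a monotone function $g$ close to an arbitrary input $f\colon[n]^d\to\mathbb R$, while reading only a few values of $f$ per query. The filter of Saks and Seshadhri (2010) takes $(\log n)^{O(d)}$ time per query and changes at most $2^{O(d^2)}$ times as many values as necessary. We remove the dependence of this error blow-up on the dimension. Our *shell filter* has blow-up $2+\varepsilon$ with high probability, in time $(\log n)^{O(d)}\operatorname{poly}(1/\varepsilon)$, and blow-up $1+\varepsilon$ in expectation, in time $(\log n)^{O_\varepsilon(d)}$. The same guarantees hold for Lipschitz functions of unbounded range and for all bounded-derivative properties, and they extend to $\ell_1$ isotonic regression. We also show that for $d\ge2$ every filter needs $(\log n)^{\Omega(d)}$ lookups, even if it is adaptive and its blow-up is unrestricted.

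## 1 Introduction

Consider a large table of risk scores, indexed by $d$ measurements, that is meant to be increasing in each of them. Some entries are corrupted, and the programs that use the table fail if they see two entries out of order. We would like to answer each request with an entry of a repaired table, without reading the whole table and without recording earlier answers. The repaired table should be exactly monotone, and it should differ from the original in few entries. This paper shows that such a local repair can be almost as accurate as the best global one.

Property-preserving reconstruction was introduced by Ailon et al. (2008), whose algorithms may remember their earlier answers. Saks and Seshadhri (2010) defined *local filters*, in which different queries share only a random seed. These are an early example of local computation algorithms (Rubinfeld et al., 2011). The *error blow-up* of a filter is the number of values it changes, divided by the least number that must be changed. For monotonicity on $[n]^d$, Saks and Seshadhri obtained blow-up $2^{O(d^2)}$ in time $(\log n)^{O(d)}$. To our knowledge this has not been improved, and it has remained open whether such a running time is compatible with a blow-up independent of $d$.

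One line of later work drops the bound on the blow-up and asks only that correct inputs be left alone. Then $(1+\log n)^d$ deterministic lookups suffice, for monotonicity (Bhattacharyya et al., 2012) and for the Lipschitz property (Jha and Raskhodnikova, 2013). These papers and Berman et al. (2014a) give nearly matching lower bounds for nonadaptive filters. For adaptive filters, Awasthi et al. (2014) proved a lower bound of $2^{\Omega(d)}$ on the hypercube.

Another line obtains blow-up 2 from local algorithms for maximal matching. Lange et al. (2022) treat Boolean functions on posets, Lange and Vasilyan (2023) treat the $\ell_1$ distance up to an additive error, and Lange et al. (2025) treat Lipschitz functions of bounded range. Their cost bounds are at least polynomial in the number of points with which one point can form a violation. For monotonicity on $[n]^d$, that number is $n^d-1$.

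We make two contributions. The main one is a filter whose running time has the same form as that of Saks and Seshadhri and whose blow-up is $2+\varepsilon$ in every dimension. With a larger exponent, its expected blow-up is $1+\varepsilon$ (Theorem 4). The guarantees have no additive term, so they apply even when a single value is corrupted. The second contribution is a lower bound for adaptive filters (Theorem 8). Together they show that reconstruction with any fixed expected blow-up greater than 1 has lookup complexity $(1+\log n)^{\Theta(d)}$, up to constant factors, for all $n,d\ge2$.

Like Saks and Seshadhri, we first discard suspect points and then rebuild the function from samples of the remaining ones. The new step is a rule for rebuilding, whose damage is an arbitrarily small fraction of the number of discarded points (Proposition 3). The rule also tolerates violations that the first stage has missed, so that stage can be run on a sparse graph.

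Section 2 fixes the model. Section 3 studies a deterministic clamping filter and locates the source of its errors, and Section 4 constructs the shell filter. Section 5 treats isotonic regression, Section 6 gives the lower bound, and Section 7 lists what remains open. The proofs are in the appendices.

## 2 Notation and prerequisites

We write $\log$ for the binary logarithm. The domain is $D=[n_1]\times\dots\times[n_d]$, with all $n_i\ge2$ and the coordinatewise order. Put
$$N=|D|,\qquad \ell_i=\lfloor\log n_i\rfloor+1,\qquad \Lambda=\ell_1\cdots\ell_d .$$
Then $2^d\le\Lambda$, $3^d\le\Lambda^2$ and $\log N\le\Lambda$. On $[n]^d$, the expression $(\log n)^{O(d)}$ stands for $\Lambda^{O(1)}$. A point $y$ lies *between* $x$ and $z$ if $\min(x_i,z_i)\le y_i\le\max(x_i,z_i)$ for every $i$.

We treat properties of the form
$$\mathcal P=\{g\colon D\to\mathbb R \mid g(x)-g(y)\le m(x,y)\text{ for all }x,y\in D\},$$
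under the following standing assumption.

**Condition 1 (Additive difference bounds).** The function $m\colon D^2\to(-\infty,\infty]$ satisfies $m(x,x)=0$ and $m(x,z)\le m(x,y)+m(y,z)$, with equality whenever $y$ lies between $x$ and $z$.

For monotonicity, $m(x,y)$ is $0$ if $x\le y$ and $\infty$ otherwise. For the Lipschitz property, $m(x,y)=\|x-y\|_1$. The bounded-derivative properties of Chakrabarty et al. (2017) also have this form. Evaluations of $m$ and arithmetic on function values take unit time.

Let $\|g-f\|_0$ be the number of points at which $g$ and $f$ differ, and let $\operatorname{opt}(f)=\min_{g\in\mathcal P}\|g-f\|_0$. We write $x\rhd y$ if $f(x)-f(y)>m(x,y)$, and then call the pair $\{x,y\}$ *violated*. By Condition 1, $\rhd$ is a strict partial order.

**Definition 1 (Local filter).** A local filter receives a query $x\in D$, a random seed and oracle access to $f\colon D\to\mathbb R$. It returns a value $g(x)$ determined by these three inputs. For every seed, $g$ must belong to $\mathcal P$, and $g$ must equal $f$ if $f\in\mathcal P$. Calls to the oracle are *lookups*.

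We use the standard hierarchy on the grid. Arrange $[n_i]$ in a binary search tree by making $\lfloor(u+v)/2\rfloor$ the root of the interval $[u,v]$ and recursing on both sides. The tree has $\ell_i$ levels. Let $I_i(w)$ be the interval with root $w$. The *cell* of $h\in D$ is $C(h)=\prod_i I_i(h_i)$, and the *ancestors* of $x$ are the points of
$$A(x)=\{h\in D: x\in C(h)\}.$$
Thus $x\in A(x)$, $|A(x)|\le\Lambda$, and $A(h)\subseteq A(x)$ for $h\in A(x)$. Any two points have a common ancestor between them, obtained by taking lowest common ancestors in each coordinate.

Finally, $\operatorname{clamp}(t,l,u)=\min\{\max\{t,l\},u\}$. We use this formula also when $l>u$.

## 3 Warm-up: A deterministic filter

### 3.1 Clamping along the hierarchy

**Definition 2 (Plain clamping filter).** For $v\colon D\to\mathbb R$, define $g=\mathcal Cv$ recursively, ancestors first, by
$$g(x)=\operatorname{clamp}\Big(v(x),\ \max_{h\in A(x)\setminus\{x\}}\{g(h)-m(h,x)\},\ \min_{h\in A(x)\setminus\{x\}}\{g(h)+m(x,h)\}\Big),\tag{1}$$
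where $\max\emptyset=-\infty$ and $\min\emptyset=\infty$.

This is a variant of the filters of Bhattacharyya et al. (2012) and Jha and Raskhodnikova (2013). Recursive clamping is also used by Cummings and Durfee (2020) to bound sensitivity, and by Bladt et al. (2026) to enforce a mean value property. The value $g(x)$ depends only on the restriction of $v$ to $A(x)$.

**Proposition 1 (Properties of clamping).** *For every $v\colon D\to\mathbb R$, the following hold.*

1. *The lower bound in (1) never exceeds the upper bound, and $\mathcal Cv\in\mathcal P$.*
2. *If $v(x)-m(x,h)\le v(h)\le v(x)+m(h,x)$ for all $h\in A(x)$, then $\mathcal Cv(x)=v(x)$.*

*Proof.* See Appendix A.

### 3.2 Investigating the error

The map $f\mapsto\mathcal Cf$ is a local filter, but its blow-up is large. For monotonicity on $[n]$, take an increasing function and raise its value at the root above all the others. One change would repair it, whereas $\mathcal C$ changes the whole right half.

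No deterministic filter avoids this problem. Suppose that it makes $q$ lookups on the input $f\equiv1$ when queried at the least point of $D$. Set all the other values to $0$. Then $\operatorname{opt}(f)\le q$, but the output is at least $1$ everywhere, so at least $N-q$ values change.

We therefore apply $\mathcal C$ to a randomised estimate $v$ instead of $f$. For $x\in C(h)$, the values at $h$ that are compatible with $f(x)$ form the interval
$$J_h(x)=[a_h(x),b_h(x)],\qquad a_h(x)=f(x)-m(x,h),\quad b_h(x)=f(x)+m(h,x).$$
Say that $x\in C(h)$ *conflicts* with $h$ if $v(h)\notin J_h(x)$. Since $J_x(x)=\{f(x)\}$, Proposition 1 gives
$$x\text{ conflicts with no }h\in A(x)\quad\Longrightarrow\quad\mathcal Cv(x)=f(x).\tag{2}$$
So the values $v(h)$ can be chosen separately. However, a corrupted point lies in up to $\Lambda$ cells. We will therefore make the number of good points that conflict with $h$ much smaller than $1/\Lambda$ times the number of bad points in $C(h)$.

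## 4 The shell filter

### 4.1 Definition

Fix $h\in D$ and a coordinate $i$. Suppose that $I_i(h_i)$ has $p$ points on one side of $h_i$, and put $p_j=\lfloor p/2^j\rfloor$. For each $j\ge0$ with $p_j\ge1$, the points on that side whose distance from $h_i$ lies in $(p_{j+1},p_j]$ form a *segment*. We do this on both sides, and also count $\{h_i\}$ as a segment. There are at most $2\ell_i-1$ segments.

The *successor* of a segment is the next segment towards $h_i$, and $\{h_i\}$ is its own successor. Segment $j$ has $\lceil p_j/2\rceil$ points, so every segment is between one and three times as large as its successor.

A *shell* of $h$ is a product of segments, one in each coordinate. The shells partition $C(h)$, and there are at most $2^d\Lambda\le\Lambda^2$ of them. The successor $Q'$ of a shell $Q$ is the product of the successors of its segments. Taking successors repeatedly leads to $\{h\}$, and
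$$|Q'|\le|Q|\le3^d|Q'|,\qquad\text{every }y\in Q'\text{ lies between }h\text{ and every }x\in Q.\tag{3}$$

Fix an integer $K\ge16\Lambda^2$. Two shells of the same point, possibly equal, are *linked* if their sizes differ by a factor of at most $K$. Every shell is linked to its successor. We join linked shells by expanders. Expanders are used in a similar way in the sorting network of Ajtai et al. (1983) and the reliable spanners of Buchin et al. (2020).

**Lemma 2 (Comparison graph).** *There is a graph $H$ on $D$, with loops allowed, whose degrees are $K^{O(1)}$ and whose neighbourhoods can be listed in time $K^{O(1)}$, with the following property. If $Q$ and $R$ are linked and $X\subseteq Q$, then the set $\Gamma(X)$ of neighbours of $X$ satisfies*
$$|\Gamma(X)\cap R|\ge\min\{K^2|X|,\ (1-1/K)|R|\}.\tag{4}$$

*Proof.* See Appendix B.1.

A *cover* is a set $S\subseteq D$ that meets every violated edge of $H$. Violated pairs that are not edges of $H$ may remain outside $S$. We describe what remains of each shell by two extreme quantiles.

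**Definition 3 (Accurate summaries).** Let $Q$ be a shell of $h$. Numbers $L(Q)\in[-\infty,\infty)$ and $U(Q)\in(-\infty,\infty]$ are *accurate* for $S$ if:

- (A1) At most $4|Q|/K$ points $x\in Q\setminus S$ have $a_h(x)>L(Q)$, and at most $4|Q|/K$ have $b_h(x)<U(Q)$.
- (A2) If $L(Q)$ is finite, more than $|Q|/K$ points $x\in Q\setminus S$ have $a_h(x)\ge L(Q)$. If $U(Q)$ is finite, more than $|Q|/K$ have $b_h(x)\le U(Q)$.

The summaries depend on $h$, which we omit from the notation. Those of different shells may contradict each other, and we let the larger shell prevail.

**Definition 4 (Shell filter).** For $h\in D$, list the shells $Q_1,\dots,Q_e$ of $h$ in nondecreasing order of size, breaking ties in a fixed way. Given their summaries, put
$$t_0=f(h),\qquad t_j=\operatorname{clamp}\big(t_{j-1},L(Q_j),U(Q_j)\big),\qquad v(h)=t_e.\tag{5}$$
The *shell filter* returns $g=\mathcal Cv$.

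All the $t_j$ are finite. Section 4.3 specifies how $S$ and the summaries are computed.

### 4.2 Near-optimal error

The following deterministic statement is the core of the analysis.

**Proposition 3 (Few conflicts).** *Suppose that $S$ is a cover and all summaries are accurate for $S$. Then, for each $h$, at most $(32\Lambda^4/K)\,|S\cap C(h)|$ points of $C(h)\setminus S$ conflict with $h$. Consequently,*
$$\|g-f\|_0\le(1+32\Lambda^5/K)\,|S|.$$

*Proof.* See Appendix B.2.

Informally, a shell $Q$ has many conflicts only if a shell at least as large has overruled it. The expanders carry the values of that shell towards $h$, through successively smaller shells. These values cannot reach a shell linked to $Q$, because $S$ would then miss a violated edge. They must be stopped by a shell that is much larger than $Q$ and lies mostly in $S$. That shell pays for the conflicts in $Q$.

**Theorem 4 (Near-optimal error).** *Assume Condition 1. Let $\varepsilon,\delta\in(0,1/2]$, and let $k\ge1$ be an integer. Algorithm 1 below is a local filter for $\mathcal P$ such that, for every $f\colon D\to\mathbb R$:*

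1. *With probability at least $1-\delta$, $\ \|g-f\|_0\le(2+\varepsilon)\operatorname{opt}(f)$.*
2. *$\mathbb E\|g-f\|_0\le(1+1/k+\varepsilon)\operatorname{opt}(f)$.*
3. *The seed length, and the worst-case time and number of lookups per query, are at most $\big(\Lambda\varepsilon^{-1}\log(1/\delta)\big)^{O(k^2)}$, with an absolute constant in the exponent.*

*Proof.* See Appendix B.5.

Taking $k=1$ and $\delta=N^{-10}$ gives blow-up $2+\varepsilon$ on $[n]^d$ in time $(\log n)^{O(d)}\operatorname{poly}(1/\varepsilon)$. Taking $k=\lceil1/\varepsilon\rceil$ gives expected blow-up $1+2\varepsilon$.

### 4.3 Computational aspects

Summaries are found by sampling. Given $\delta_0\in(0,1/2]$, let $s=\lceil5\ln(4N\Lambda^2/\delta_0)\rceil$. The seed contains independent uniform integers $w_1,\dots,w_{sK}$, each with $\lceil\log(10N)\rceil$ bits.

Number the points of a shell $Q$ of $h$ lexicographically from $0$, and sample those numbered $w_j\bmod|Q|$. Let $a_h^*$ and $b_h^*$ equal $a_h$ and $b_h$ outside $S$, and equal $-\infty$ and $\infty$ on $S$. Counting repetitions, set
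$$L(Q)=\text{the }2s\text{-th largest sampled value of }a_h^*,\qquad U(Q)=\text{the }2s\text{-th smallest sampled value of }b_h^*.\tag{6}$$

**Lemma 5 (Sampled summaries).** *For fixed $f$ and $S$, with probability at least $1-\delta_0$ the summaries (6) are accurate for all shells of all points.*

*Proof.* See Appendix B.3.

The graph $H$ has small degree, so known techniques give a small cover. We use the link between violations and vertex covers (Fischer et al., 2002), the bipartite graph of a partial order (Fulkerson, 1956), local simulation of augmenting paths (Nguyen and Onak, 2008), and the layered covers of Faour and Kuhn (2020). Efficiency comes from the algorithm of Ghaffari (2022).

**Lemma 6 (Local cover).** *For every $k\ge1$ there is an algorithm that answers membership queries to a set $S\subseteq D$, determined by $f$ and a random seed. Its seed length, time and number of lookups are at most $(K\log(1/\delta_0))^{O(k^2)}$. On an event $\mathcal E$ of probability at least $1-\delta_0$, the set $S$ is a cover with $|S|\le2\operatorname{opt}(f)$. Moreover, $\mathbb E[|S|\mathbf 1_{\mathcal E}]\le(1+1/k)\operatorname{opt}(f)$.*

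*Proof.* See Appendix B.4.

**Algorithm 1 (Answering a query $x$).** Put $K=\lceil128\Lambda^5/\varepsilon\rceil$ and $\delta_0=\frac12\min\{\delta,\varepsilon/(2N)\}$. The seed consists of a seed for Lemma 6 and, independently, the integers $w_j$.

1. For every $h\in A(x)$ and every shell of $h$, compute (6). Use Lemma 6 to decide which sampled points lie in $S$.
2. Compute $v$ on $A(x)$ by (5).
3. Compute $g$ on $A(x)$ by (1), and return $g(x)$.

## 5 Extension to isotonic regression

The $\ell_1$ distance between two functions is the sum, over thresholds, of the Hamming distances between their level sets. Berman et al. (2014b) use this in property testing. The cost of our filter is polylogarithmic in each side length, so we can treat the threshold as one more coordinate.

**Corollary 7 (Local $\ell_1$ isotonic regression).** *Let $T\ge2$ be an integer. For monotonicity of functions $f\colon D\to\{0,\dots,T\}$, there is a local filter with the guarantees of Theorem 4 in which both $\|g-f\|_0$ and $\operatorname{opt}(f)$ are measured in the $\ell_1$ distance, and $\Lambda$ is replaced by $\Lambda(1+\log T)$.*

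*Proof.* See Appendix B.6.

## 6 A lower bound for adaptive filters

The lower bound holds under weaker requirements than Definition 1. A *$(\delta_1,\delta_2)$-weak filter* must produce $g\in\mathcal P$ with probability at least $1-\delta_1$, for each $f$. It must also return $g(x)=f(x)$ with probability at least $1-\delta_2$, for each $f\in\mathcal P$ and each $x$. Its lookups may be adaptive, and its blow-up is unrestricted.

**Theorem 8 (Lookup lower bound).** *Let $n,d\ge2$, $\ell=\lfloor\log n\rfloor+1$ and $\gamma=1-\delta_1-2\delta_2>0$. Suppose that a $(\delta_1,\delta_2)$-weak filter for monotonicity, or for the Lipschitz property, on $[n]^d$ makes at most $q$ lookups per query. If $\ell\ge3$, then*
$$q\ge\gamma\Big(\frac{\ell}{2e\ln\ell}\Big)^{\lfloor d/2\rfloor}.$$
*In all cases $q\ge\frac\gamma2\Lambda^c$, where $c>0$ is an absolute constant.*

*Proof.* See Appendix C.

As in Awasthi et al. (2014), the proof combines two correct inputs to show that certain pairs of queries must share a lookup. We then use Hardy's inequality to limit the number of pairs that one lookup can serve.

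## 7 Discussion

Theorems 4 and 8 show that a small blow-up costs only polynomially more lookups than the bare requirement of a monotone output. We have not optimised the polynomial. Even without a bound on the blow-up, we only know that the optimal exponent of $\log n$ for adaptive filters lies between $\lfloor d/2\rfloor$ and $d$.

Below blow-up 2, our guarantee is in expectation. Since $\|g-f\|_0\ge\operatorname{opt}(f)$ always, Markov's inequality gives blow-up at most $1+(1/k+\varepsilon)/p$ with probability at least $1-p$. We do not obtain failure probability $1/N$ in this regime, nor an exponent independent of $k$. Both limitations come from Lemma 6, and a better algorithm for covers could be substituted directly.

Our bound on the seed length is the same as our bound on the running time. For growing $d$ it is larger than that of Saks and Seshadhri, which is polynomial in $d$ and $\log n$.

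## A Plain clamping: Proof of Proposition 1

Order $D$ by the sum of the depths of the coordinates in their trees, breaking ties arbitrarily. Each point then comes after its other ancestors.

*Part 1.* Suppose that $g$ is finite and satisfies all constraints on the points before $x$. For $h,h'\in A(x)\setminus\{x\}$,
$$g(h)-g(h')\le m(h,h')\le m(h,x)+m(x,h').$$
So the lower bound in (1) is at most the upper bound, and $g(x)$ is a finite number between them.

Let $y$ come before $x$, and let $h$ be a common ancestor between $x$ and $y$. Then $h\ne x$, since otherwise $x$ would come before $y$. Therefore
$$g(x)-g(y)=\big(g(x)-g(h)\big)+\big(g(h)-g(y)\big)\le m(x,h)+m(h,y)=m(x,y).$$
In the same way $g(y)-g(x)\le m(y,x)$. Induction gives $g\in\mathcal P$.

*Part 2.* We prove by induction over $h\in A(x)$ that
$$v(x)-m(x,h)\le g(h)\le v(x)+m(h,x).\tag{7}$$
By assumption, $v(h)$ satisfies these inequalities. Let $h'\in A(h)\setminus\{h\}$. Then $h'\in A(x)$, and (7) for $h'$ together with the triangle inequality gives
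$$g(h')-m(h',h)\le v(x)+m(h,x),\qquad g(h')+m(h,h')\ge v(x)-m(x,h).$$
Each inequality is trivial when its left side is infinite. Thus the clamp at $h$ cannot raise $v(h)$ above the right side of (7), or lower it below the left side. This proves (7), and $h=x$ gives $g(x)=v(x)$. ∎

## B Proofs for the shell filter

### B.1 Expansion: Proof of Lemma 2

We use the following result of Alon et al. (1992). For an integer $\nu\ge1$ and $\theta\in(0,1)$, one can construct in time $\operatorname{poly}(\nu/\theta)$ a multiset $\Sigma\subseteq\mathbb F_2^\nu$ of size $O(\nu^2/\theta^2)$ such that $|\mathbb E_{\xi\in\Sigma}(-1)^{\langle z,\xi\rangle}|\le\theta$ for all $z\ne0$.

Let $\tilde X,\tilde Y\subseteq\mathbb F_2^\nu$ have densities $\mu_X,\mu_Y$, and let $u\in\mathbb F_2^\nu$ and $\xi\in\Sigma$ be independent and uniform. Fourier expansion and the Cauchy–Schwarz inequality give
$$\big|\mathbb P(u\in\tilde X,\ u+\xi\in\tilde Y)-\mu_X\mu_Y\big|\le\theta\sqrt{\mu_X(1-\mu_X)\mu_Y(1-\mu_Y)}.\tag{8}$$

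For linked shells $Q,R$, let $\nu\ge1$ be minimal with $2^\nu\ge\max(|Q|,|R|)$, and take $\theta=1/(3K^2)$. Read $u\in\mathbb F_2^\nu$ as a binary integer, and let $\pi_Q(u)$ be the point of $Q$ numbered $u\bmod|Q|$. Define $\pi_R$ likewise. Each fibre of $\pi_Q$ has density between $1/(2|Q|)$ and $2/|Q|$, and has at most $4K$ elements. The same holds for $R$. Put in $H$ the edges
$$\{\pi_Q(u),\pi_R(u+\xi)\},\qquad u\in\mathbb F_2^\nu,\ \xi\in\Sigma.$$
This construction is symmetric in $Q$ and $R$.

Let $X\subseteq Q$ and $Y=R\setminus\Gamma(X)$. If $|Y|\le|R|/K$, then (4) holds. Otherwise apply (8) to $\pi_Q^{-1}(X)$ and $\pi_R^{-1}(Y)$. The probability in (8) is zero, so
$$\frac{|X|}{2|Q|}\cdot\frac1{2K}\le\mu_X\mu_Y\le\theta^2(1-\mu_Y)\le\frac{2\theta^2\,|\Gamma(X)\cap R|}{|R|}.$$
Since $|R|\ge|Q|/K$, this gives $|\Gamma(X)\cap R|\ge|X|/(8K^2\theta^2)\ge K^2|X|$.

A point lies in one shell of each of at most $\Lambda$ ancestors. Each such shell is linked to at most $\Lambda^2$ shells, and each link contributes at most $4K|\Sigma|=O(K^5\Lambda^2)$ neighbours. All of them can be enumerated directly, and $\Lambda\le K$. ∎

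### B.2 Few conflicts: Proof of Proposition 3

Fix $h$, drop it from the subscripts, and put
$$t=v(h),\qquad\sigma=|S\cap C(h)|,\qquad\zeta=16\cdot3^d/K\le1.$$

**Step 1: What an edge implies.** Let $x,y\in C(h)\setminus S$ be adjacent in $H$. The pair is not violated, because $S$ is a cover. Hence $f(x)-f(y)\le m(x,y)\le m(x,h)+m(h,y)$, which gives
$$a(x)\le b(y).\tag{9}$$
If in addition $y$ lies between $x$ and $h$, then $m(x,h)=m(x,y)+m(y,h)$ and $m(h,x)=m(h,y)+m(y,x)$. Hence
$$a(x)\le a(y),\qquad b(y)\le b(x).\tag{10}$$
These inequalities are trivial when $a(x)=-\infty$ or $b(x)=\infty$, respectively. Define
$$P=\{x\in C(h)\setminus S:a(x)>t\},\qquad W=\{x\in C(h)\setminus S:b(x)\le t\}.$$
By (9), (10) and (3), every shell $Q$ satisfies
$$\Gamma(P)\cap W=\emptyset,\qquad\Gamma(P\cap Q)\cap Q'\subseteq P\cup S,\qquad\Gamma(W\cap Q)\cap Q'\subseteq W\cup S.\tag{11}$$

**Step 2: Heavy shells are small.** Call $Q$ *heavy* if $|P\cap Q|>4|Q|/K$. We claim that a heavy shell has
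$$|Q|\le2\cdot3^d\sigma/K.\tag{12}$$

By (A1), $L(Q)>t$. So there is a shell $R_0$, equal to $Q$ or later in the list, with $U(R_0)\le t$. Otherwise the running value in (5) would exceed $t$ after $Q$ is processed, and would stay above $t$ until the end. We have $|R_0|\ge|Q|$, and (A2) gives
$$|W\cap R_0|>|R_0|/K.$$

Put $R_{i+1}=R_i'$, and let $j$ be the first index with $|R_j|\le K|Q|$. It exists because the sequence reaches $\{h\}$. Also $|R_j|\ge|Q|$. This is clear if $j=0$, and otherwise $|R_j|\ge|R_{j-1}|/3^d>K|Q|/3^d\ge|Q|$. Thus $Q$ and $R_j$ are linked.

Since $K^2|P\cap Q|>|R_j|$, inequality (4) shows that $\Gamma(P\cap Q)$ contains at least $(1-1/K)|R_j|$ points of $R_j$. By (11), none of them is in $W$. Hence $|W\cap R_j|\le|R_j|/K$.

Let $i$ be the first index with $|W\cap R_i|\le|R_i|/K$. We have shown that $1\le i\le j$. Now
$$K^2|W\cap R_{i-1}|>K|R_{i-1}|\ge|R_i|.$$
By (4) and (11), at least $(1-1/K)|R_i|$ points of $R_i$ lie in $W\cup S$. Consequently,
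$$\sigma\ge\Big(1-\frac2K\Big)|R_i|\ge\frac{|R_{i-1}|}{2\cdot3^d}>\frac{K|Q|}{2\cdot3^d},$$
where the last step uses $i-1<j$. This proves (12).

**Step 3: Every shell satisfies $|P\cap Q|\le\zeta\sigma$.** We use induction on the number of successor steps from $Q$ to $\{h\}$. For a heavy shell the bound follows from (12). If $Q=\{h\}$ is not heavy, then $|P\cap Q|\le4/K<1$, so $P\cap Q$ is empty.

Suppose that $Q\ne\{h\}$ is not heavy. By (11) and the induction hypothesis,
$$|\Gamma(P\cap Q)\cap Q'|\le\zeta\sigma+\sigma\le2\sigma.$$
By (4), either $K^2|P\cap Q|\le2\sigma$ or $(1-1/K)|Q'|\le2\sigma$. The first case gives the bound at once. In the second case $|Q'|\le4\sigma$, so
$$|P\cap Q|\le\frac{4|Q|}K\le\frac{4\cdot3^d|Q'|}K\le\zeta\sigma.$$
Summing over the shells gives $|P|\le\Lambda^2\zeta\sigma$.

**Step 4: Conflicts in the other direction.** Put
$$\bar P=\{x\in C(h)\setminus S:b(x)<t\},\qquad\bar W=\{x\in C(h)\setminus S:a(x)\ge t\}.$$
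By (9) and (10), these sets also satisfy (11). If $|\bar P\cap Q|>4|Q|/K$, then (A1) gives $U(Q)<t$. The running value is then below $t$ after $Q$ is processed, so a later shell $R_0$ has $L(R_0)\ge t$. Thus $|R_0|\ge|Q|$ and, by (A2), $|\bar W\cap R_0|>|R_0|/K$. The rest of Steps 2 and 3 applies unchanged, and $|\bar P|\le\Lambda^2\zeta\sigma$.

The points of $C(h)\setminus S$ that conflict with $h$ are those of $P\cup\bar P$. There are at most $2\Lambda^2\zeta\sigma\le32\Lambda^4\sigma/K$ of them. Finally, (2) gives
$$\|g-f\|_0\le|S|+\frac{32\Lambda^4}K\sum_{h\in D}|S\cap C(h)|\le\Big(1+\frac{32\Lambda^5}K\Big)|S|,$$
because each point lies in at most $\Lambda$ cells. ∎

### B.3 Sampling: Proof of Lemma 5

Fix $h$ and a shell $Q$. The $sK$ samples are independent, and each equals a given point with probability between $0.9/|Q|$ and $1.1/|Q|$. Order $Q$ by decreasing $a_h^*$, breaking ties arbitrarily. Let $F_1$ consist of the first $\lfloor|Q|/K\rfloor$ points and $F_2$ of the first $\lceil4|Q|/K\rceil$ points.

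The expected number of samples is at most $1.1s$ in $F_1$ and at least $3.6s$ in $F_2$. By the Chernoff bounds, except with probability $2e^{-s/5}$, fewer than $2s$ samples lie in $F_1$ and at least $2s$ lie in $F_2$. In that case the $2s$-th sample in our order lies in $F_2\setminus F_1$.

It follows that at most $|F_2|-1<4|Q|/K$ points have $a_h^*>L(Q)$, and at least $|F_1|+1>|Q|/K$ points have $a_h^*\ge L(Q)$. If $L(Q)$ is finite, the latter points lie outside $S$. This proves (A1) and (A2) for $L(Q)$, and the argument for $U(Q)$ is symmetric.

There are at most $N\Lambda^2$ pairs $(h,Q)$, so the total failure probability is at most $4N\Lambda^2e^{-s/5}\le\delta_0$. ∎

### B.4 Local covers: Proof of Lemma 6

We use two published results.

- **Maximal independent sets** (Ghaffari, 2022, in the form stated by Lange et al., 2022). Suppose that we can list neighbours in a graph with $N'$ vertices and maximum degree $\Delta'$. For any $\delta'\in(0,1/2]$, an algorithm with seed length and time per query $\operatorname{poly}(\Delta',\log(N'/\delta'))$ answers membership queries to a set determined by the graph and the seed. With probability at least $1-\delta'$, this set is a maximal independent set.
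- **Augmenting paths** (Hopcroft and Karp, 1973). Suppose that a matching has no augmenting path shorter than $2j-1$. After augmenting along a maximal family of vertex-disjoint augmenting paths of length $2j-1$, it has none of length at most $2j-1$.

**The bipartite graph.** Let $G$ have a left copy $X$ and a right copy $Y$ of $D$. Join the left copy of $x$ to the right copy of $y$ when $\{x,y\}$ is an edge of $H$ and $x\rhd y$. Its degrees are at most some $\Delta=K^{O(1)}$, and listing a neighbourhood takes $K^{O(1)}$ time and lookups.

Every matching $M$ of $G$ satisfies
$$|M|\le\operatorname{opt}(f).\tag{13}$$
Indeed, view its edges as arcs on $D$. They form vertex-disjoint paths, because $\rhd$ has no cycles. By transitivity, any two points of one path form a violated pair. So a function in $\mathcal P$ agrees with $f$ at no more than one point of each path, which proves (13).

**The matching.** Put $M_0=\emptyset$. For $j=1,\dots,k$, obtain $M_j$ from $M_{j-1}$ by augmenting along a maximal family of vertex-disjoint augmenting paths of length $2j-1$. Then $M=M_k$ has no augmenting path of length at most $2k-1$.

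To compute this locally, describe a path by its left starting vertex and $2j-1$ indices in $[\Delta]$. Form an auxiliary graph on all such descriptions. Two descriptions are adjacent if they give distinct $M_{j-1}$-augmenting paths with a common vertex. The augmenting paths in a maximal independent set of this graph form the required family.

The auxiliary graph has $N\Delta^{2j-1}$ vertices and degree at most $(2j)^2\Delta^{2j-1}$. A neighbourhood can be listed with $\Delta^{O(j)}$ queries to $G$ and $M_{j-1}$. The partner of a vertex in $M_j$ can be found with $\Delta^{O(j)}$ queries to $G$, to $M_{j-1}$ and to the independent set.

Use Ghaffari's algorithm in each phase, with a fresh seed and failure probability $\delta_0/k$. Let $\mathcal E$ be the event that all phases succeed. Multiplying the costs of the phases, and using $\log N\le K$, we find that a query to $M$ costs $(K\log(1/\delta_0))^{O(k^2)}$. If a call exceeds its time bound or meets an inconsistency, we stop it and return a fixed default answer. This cannot happen on $\mathcal E$.

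**The cover.** Work on $\mathcal E$. Let $X_0$ be the set of unmatched left vertices. For $j=1,\dots,k$, let $Y_j$ be the set of neighbours of $X_{j-1}$ outside $Y_1\cup\dots\cup Y_{j-1}$. Every vertex of $Y_j$ is matched, since otherwise there would be an augmenting path of length $2j-1$. Let $X_j$ be the set of partners of $Y_j$, and put
$$Z_j=(Y_1\cup\dots\cup Y_j)\ \cup\ \big(X\setminus(X_0\cup\dots\cup X_{j-1})\big).$$
An edge whose left end is outside $Z_j$ has its right end in $Z_j$. So $Z_j$ is a vertex cover of $G$. Since $|X\setminus X_0|=|M|$ and $|X_i|=|Y_i|$ for $i\ge1$,
$$|Z_j|=|M|+|Y_j|,\qquad\sum_{j=1}^k|Y_j|\le|M|.$$

Choose $j$ uniformly from $[k]$, as an independent part of the seed. Let $S$ be the set of points of $D$ with a copy in $Z_j$. Then $S$ is a cover. By (13), its size is at most $2\operatorname{opt}(f)$, and its average size over $j$ is at most $(1+1/k)\operatorname{opt}(f)$.

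Membership in $Z_j$ is determined by $G$ and $M$ within distance $2k$ of the vertex, which takes $\Delta^{O(k)}$ queries. We run the same procedure, with its time bound, outside $\mathcal E$, so $S$ is defined for every seed. ∎

### B.5 Near-optimal error: Proof of Theorem 4

For each seed, the set $S$, the summaries and $v$ are determined by $f$ and do not depend on the query. So Algorithm 1 returns the values of the single function $g=\mathcal Cv$, which lies in $\mathcal P$ by Proposition 1.

If $f\in\mathcal P$, then $f(h)\in J_h(x)$ for all $x\in C(h)$. For every seed we then have $L(Q)\le f(h)\le U(Q)$ for all shells $Q$ of $h$. Hence $v=f$, and $g=f$ by (2). So the algorithm is a local filter, and we may assume that $\operatorname{opt}(f)\ge1$.

The samples are independent of $S$. By Lemmas 5 and 6, with probability at least $1-2\delta_0$ the event $\mathcal E$ holds and all summaries are accurate. Proposition 3 then gives
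$$\|g-f\|_0\le(1+\varepsilon/4)|S|\le(2+\varepsilon)\operatorname{opt}(f).$$
This proves part 1. Bounding the error by $N$ on the remaining event, we obtain
$$\mathbb E\|g-f\|_0\le(1+\varepsilon/4)(1+1/k)\operatorname{opt}(f)+2\delta_0N\le(1+1/k+\varepsilon)\operatorname{opt}(f),$$
since $2\delta_0N\le\varepsilon/2$. This proves part 2.

A query makes at most $\Lambda^3sK$ calls to Lemma 6, and the remaining work is polynomial in $sK$. Each of $s$, $K$ and $\log(1/\delta_0)$ is polynomial in $\Lambda\varepsilon^{-1}\log(1/\delta)$. This proves part 3. ∎

### B.6 Isotonic regression: Proof of Corollary 7

For $f\colon D\to\{0,\dots,T\}$, define $\hat f(x,t)=\mathbf 1\{f(x)+t>T\}$ on $D\times[T]$. Then $\|\hat f-\hat g\|_0=\|f-g\|_1$. The monotone Boolean functions on $D\times[T]$ are exactly the functions $\hat g$ with $g\colon D\to\{0,\dots,T\}$ monotone.

Some optimal monotone $\ell_1$ fit to $f$ takes values in $\{0,\dots,T\}$. To see this, truncate an optimal fit to $[0,T]$, add a single uniform variable from $[0,1)$ to all its values, and round down. The result is monotone, and its expected error is no larger because $f$ is integer-valued. Hence $\operatorname{opt}(\hat f)$ is at most the $\ell_1$ distance from $f$ to monotonicity.

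Apply Theorem 4 to $\hat f$. For monotonicity, $m$ takes only the values $0$ and $\infty$, so every output of the filter is a value of its input. The output is therefore Boolean, and equals $\hat g$ for a monotone $g$. Binary search finds $g(x)$ with $O(\log T)$ queries to $\hat g$. ∎

## C Lower bound: Proof of Theorem 8

We treat monotonicity first, using only Boolean inputs. Let $r\ge3$ and $\kappa\ge1$ be integers, and put $\Omega=[2^{r-1}]$. A *dyadic box* is a product of $\kappa$ dyadic intervals of $\Omega$. Suppose that we have:

- a map $\Phi$ from $D$ to subsets of $\Omega^\kappa$, such that $z\le z'$ implies $\Phi(z)\subseteq\Phi(z')$;
- a point $z_B\in D$ for each dyadic box $B$, such that $\Phi(z_B)=B$, and $B\subseteq B'$ implies $z_B\le z_{B'}$.

We will show that
$$q\ge\gamma\Big(\frac r{2e\ln r}\Big)^\kappa,\tag{14}$$
and construct such maps at the end.

**Step 1: Queries must share lookups.** The functions
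$$f_0(z)=\mathbf 1\{\Phi(z)\ne\emptyset\},\qquad f_B(z)=\mathbf 1\{\Phi(z)\not\subseteq B\}$$
are monotone. They differ exactly on $E_B=\{z:\emptyset\ne\Phi(z)\subseteq B\}$.

For $u\in\Omega^\kappa$, let $\alpha_u(z)$ be the probability that the filter looks up $z$ on input $f_0$ and query $z_{\{u\}}$. Let $\beta_B(z)$ be the corresponding probability for input $f_B$ and query $z_B$. Each of these functions has sum at most $q$.

Fix $u\in B$. Let $f(z)=f_0(z)$ where $\alpha_u(z)\ge\beta_B(z)$, and $f(z)=f_B(z)$ elsewhere. For a given seed, the query $z_{\{u\}}$ runs identically on $f$ and $f_0$, unless its run on $f_0$ looks up a point of $E_B$ with $\alpha_u<\beta_B$. Likewise, the query $z_B$ runs identically on $f$ and $f_B$, unless its run on $f_B$ looks up a point of $E_B$ with $\alpha_u\ge\beta_B$.

So on input $f$, the filter returns $g(z_{\{u\}})=1$ and $g(z_B)=0$ with probability at least
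$$1-2\delta_2-\sum_{z\in E_B}\min\{\alpha_u(z),\beta_B(z)\}.$$
Since $z_{\{u\}}\le z_B$, this probability is at most $\delta_1$. Thus
$$\sum_{z\in E_B}\min\{\alpha_u(z),\beta_B(z)\}\ge\gamma\qquad\text{for all }u\in B.\tag{15}$$

**Step 2: One lookup serves few pairs.** Choose $B$ at random as follows. Independently in each coordinate, choose $j$ uniformly from $\{0,\dots,r-1\}$, and then a uniform dyadic interval of length $2^j$. Given $B$, choose $u$ uniformly in $B$. Then $u$ is uniform on $\Omega^\kappa$.

Let $p'=\ln r>1$, and define $p$ by $1/p+1/p'=1$. For $\varphi\ge0$, write $\bar\varphi(B)$ for its average over $B$. We claim that for every $w\in\Omega^\kappa$,
$$\mathbb E\big[\mathbf 1\{w\in B\}\,\bar\varphi(B)^p\big]\le\Big(\frac{(2p')^p}r\Big)^{\kappa}\,\mathbb E\,\varphi(u)^p.\tag{16}$$

First let $\kappa=1$, and let $B_j$ be the dyadic interval of length $2^j$ containing $w$. Enumerate $\Omega$ so that every $B_j$ is an initial segment. Let $\varphi_1,\varphi_2,\dots$ be the values of $\varphi$ in this order, followed by zeros. For $2^j\le i<2^{j+1}$, the average of the first $i$ values is at least $\bar\varphi(B_j)/2$. Hence
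$$\sum_{j=0}^{r-1}2^j\,\bar\varphi(B_j)^p\le2^p\sum_{i\ge1}\Big(\frac{\varphi_1+\dots+\varphi_i}i\Big)^p\le(2p')^p\sum_{i\ge1}\varphi_i^p.$$
The last step is Hardy's inequality (Hardy et al., 1952, Theorem 326). Dividing by $r|\Omega|$ gives (16) for $\kappa=1$. The general case follows by applying this to one coordinate at a time.

By Hölder's inequality and (16), every $\psi\ge0$ satisfies
$$\mathbb E\big[\mathbf 1\{w\in B\}\varphi(u)\psi(B)\big]\le\lambda^\kappa\big(\mathbb E\,\varphi(u)^p\big)^{1/p}\big(\mathbb E\,\psi(B)^{p'}\big)^{1/p'},\qquad\lambda=\frac{2p'}{r^{1/p}}=\frac{2e\ln r}r.\tag{17}$$

**Step 3: Counting.** For each $z$ with $\Phi(z)\ne\emptyset$, fix $w_z\in\Phi(z)$. Then $z\in E_B$ implies $w_z\in B$. Average (15), use $\min\{\alpha,\beta\}\le\alpha^{1/p}\beta^{1/p'}$, and apply (17) for each such $z$. Hölder's inequality for the sum over $z$ then gives
$$\gamma\le\lambda^\kappa\sum_z\big(\mathbb E\,\alpha_u(z)\big)^{1/p}\big(\mathbb E\,\beta_B(z)\big)^{1/p'}\le\lambda^\kappa q.$$
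This proves (14).

**Step 4: The maps.** For $\ell\ge3$, take $r=\ell$ and $\kappa=\lfloor d/2\rfloor$, so that $|\Omega|\le n$. Put
$$\Phi(z)=\prod_{i=1}^\kappa\{u\in\Omega:\ |\Omega|+1-z_{2i-1}\le u\le z_{2i}\}.$$
For $B=\prod_i[c_i,c_i']$, let coordinates $2i-1$ and $2i$ of $z_B$ be $|\Omega|+1-c_i$ and $c_i'$. Set any remaining coordinate to $1$. Now (14) is the first bound of the theorem.

If $\ell\ge64$, then $\ell/(2e\ln\ell)\ge\ell^{1/6}$. Since $\kappa\ge d/3$, we get $q\ge\gamma\Lambda^{1/18}$.

If $\ell<64$, take instead $r=64$ and $\kappa=\lfloor d/|\Omega|\rfloor$, and put
$$\Phi(z)=\prod_{i=1}^\kappa\{u\in\Omega:\ z_{(i-1)|\Omega|+u}\ge2\}.$$
Let $z_B$ equal $2$ in the coordinates that correspond to the sides of $B$, and $1$ elsewhere. Then (14) gives $q\ge\gamma2^\kappa$. This also holds if $\kappa=0$, because a filter that reproduces both constant Boolean functions needs at least one lookup. Since $\Lambda\le2^{6d}$ and $|\Omega|$ is an absolute constant, we obtain $q\ge\frac\gamma2\Lambda^c$ with $c=1/(6|\Omega|)$.

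**The Lipschitz property.** Write $|z|=z_1+\dots+z_d$. If $f$ is Boolean and monotone, then $f(z)-|z|$ is Lipschitz. If $g$ is Lipschitz, then $g(z)+|z|$ is monotone. Subtracting $|z|$ from the input of a weak Lipschitz filter and adding it to the output therefore gives a weak monotonicity filter for Boolean inputs, with the same lookups. The argument above applies to it. ∎
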